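\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\bm}{\boldsymbol{\mu}}
\newcommand{\bn}{\boldsymbol{\nu}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Asymptotics of Littlewood--Richardson coefficients for large unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the multiplicities in tensor products of irreducible representations of $U(N)$ with highest weights of order $N$. We prove that the logarithm of every nonzero multiplicity equals, up to a uniform error $o(N^2)$, the value of a variational problem for concave functions on a triangle. We also obtain the full large deviation principle for a random irreducible component of the product.

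The integrand of the variational problem is the entropy of integer hives. We compute it for all values of its three arguments by a rigorous Bethe ansatz. On the symmetric line it is an elementary function, which confirms Kalugin's value for the entropy of twelvefold symmetric square--triangle tilings.
\end{abstract}

\section{Introduction}

The irreducible representations $V_\la$ of the unitary group $U(N)$ are labelled by {\it signatures} $\la=(\la_1\ge\dots\ge\la_N)\in\Z^N$. Expanding a normalized character of $U(N)$ in the normalized irreducible ones produces a probability measure on signatures. A basic task of asymptotic representation theory is to describe such measures for large $N$.

Borodin and Kuan \cite{BK} did this for the Plancherel characters of $U(\infty)$. Their richest regime is the one where the coordinates of the signature are of order $N$, so that the lattice remains visible in the limit. The limit shape they predicted was established in \cite{BBO}. These characters factor over the eigenvalues of the unitary matrix, and for this reason the measures are determinantal.

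There is no such factorization for the tensor product of two irreducible representations,
$$
V_\la\otimes V_\mu=\bigoplus_\nu c_{\la\mu}^\nu V_\nu,\qquad
P_{\la,\mu}(\nu)=\frac{c_{\la\mu}^\nu\dim V_\nu}{\dim V_\la\dim V_\mu}.
$$
For signatures of order $N$, Bufetov and Gorin \cite{BG} proved a law of large numbers for $P_{\la,\mu}$, following the work of Biane \cite{Bi} on much larger signatures. This gives the size of the {\it Littlewood--Richardson coefficient} $c_{\la\mu}^\nu$ for typical $\nu$ only. Belinschi, Guionnet and Huang \cite{BGH} found a general upper bound at the exponential scale $N^2$. They matched it by a lower bound for a special class of limit shapes, and the general case was left open.

By a theorem of Knutson and Tao \cite{KT}, $c_{\la\mu}^\nu$ is the number of integer points in a polytope of discrete concave functions called {\it hives}. The volume of this polytope governs the sum of two random matrices. Narayanan and Sheffield \cite{NS} proved a variational principle for the volume, with strongly concave boundary data and with an integrand defined as a limit. When the signatures are of order $N$, the volume does not approximate the number of integer points even at the exponential scale. The log-concavity of volumes is lost as well \cite{CDW}.

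The same numbers count tilings by squares and equilateral triangles \cite{Pu}, \cite{ZJ}, a standard model of a quasicrystal. Widom \cite{W} found a Bethe ansatz for this model. Kalugin \cite{Kal} solved the resulting equations at the physical level of rigor in a part of the phase diagram, see also \cite{GN}.

The goal of this paper is to find the exponential growth rate of all Littlewood--Richardson coefficients with signatures of order $N$. We have three results.

The first one (Theorem \ref{main}) states that
$$
\log c_{\la\mu}^\nu=N^2\,\sup_H\int\sigma(DH)+o(N^2)\qquad\text{whenever } c_{\la\mu}^\nu\ne0 .
$$
Here $H$ runs over the continuous hives on a triangle with boundary values given by $\la,\mu,\nu$, and $DH$ is the triple of mixed second derivatives of $H$. The only assumption is that all coordinates are $O(N)$. In particular, the triple $(\la,\mu,\nu)$ may lie on the boundary of the cone cut out by Horn's inequalities, or arbitrarily close to it.

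The second result (Theorem \ref{entropy}) is a formula for $\sigma(s_0,s_1,s_2)$. It involves two analytic functions given by an explicit geometrically convergent series. On the symmetric line the formula becomes
\begin{equation}\label{diag}
\begin{split}
\sigma(s,s,s)={}&2(3s^2+3s+1)\log\bigl(4(3s^2+3s+1)^3\bigr)-3s^2\log s\\
&-3(s+1)^2\log(s+1)-3(2s+1)^2\log(2s+1)\\
&-(3s+1)^2\log(3s+1)-(3s+2)^2\log(3s+2).
\end{split}
\end{equation}
At $s=1/\sqrt3$ this equals $2+\sqrt3$ times Kalugin's constant $\log108-2\sqrt3\log(2+\sqrt3)$. The two results are the analog for Littlewood--Richardson coefficients of the asymptotic enumeration of domino tilings by Cohn, Kenyon and Propp \cite{CKP}.

The third result (Theorem \ref{ldp}) is the large deviation principle for $P_{\la,\mu}$ with arbitrary bounded limit shapes of $\la$ and $\mu$. It settles the case left open in \cite{BGH}.

Formula (\ref{diag}) behaves like $3s^2\log(1/s)$ for small $s$, so $\sigma$ is not concave. We do not claim that the optimal $H$ is unique, and we obtain no rate in the error term.

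The proofs have two main parts. The first is a gluing statement: a hive that is close to a nondegenerate quadratic function can be changed inside a region into any other such hive, while staying exactly the same outside. Together with a rounding theorem of Karzanov \cite{Kar}, this replaces convexity. The passage from small triangles to the whole domain then follows the general scheme of \cite{CKP}, \cite{NS}.

The second part is a Bethe ansatz for a transfer matrix that adds a row to a hive. It is related to the one in \cite{W}, and our limiting linear system is of the kind considered in \cite{Kal}. As in \cite{YY}, the leading eigenvector is identified by continuity. The condensation of the Bethe roots follows from the univalence of an explicit function. For a recent combination of a variational principle and a rigorous Bethe ansatz in the six-vertex model, see \cite{BO}.

\section{Description of the Model}

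Let $e_0=(-1,-1)$, $e_1=(1,0)$, $e_2=(0,1)$. The segments $[p,p+e_k]$, $p\in\Z^2$, are the {\it edges of type $k$}. They cut the plane into unit triangles, and we use the metric in which these triangles are equilateral. Set $\Delta=\{(x,y):0\le y\le x\le1\}$. Integrals are taken with respect to $dx\,dy$, so $\Delta$ has area $1/2$. A {\it triangle of size $m$} is a lattice translate of $m\Delta$ or $-m\Delta$.

For a function $h$ on the lattice put $\nabla_kh(p)=h(p+e_k)-h(p)$, and let $|\nabla h|$ be the largest absolute value of these increments. The {\it mass} of the edge $[p,p+e_k]$ is
$$
D_kh(p)=h(p)+h(p+e_k)-h(p-e_i)-h(p-e_j)=\nabla_i\nabla_jh(p+e_k),
$$
where $\{i,j,k\}=\{0,1,2\}$. A {\it hive} is a real function on the lattice points of a convex region whose masses are nonnegative wherever they are defined. We need two known theorems.

\begin{theorem}\label{known}
(1) $c_{\la\mu}^\nu$ is the number of integer-valued hives on $N\Delta$ with
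$$
h(i,0)=\la_1+\dots+\la_i,\quad h(N,i)=h(N,0)+\mu_1+\dots+\mu_i,\quad h(i,i)=\nu_1+\dots+\nu_i .
$$

(2) For every hive $h$ on a convex polygon made of unit triangles there is an integer hive $h'$ with the following properties. It has the same increment as $h$ along each boundary edge where the increment of $h$ is an integer. It has the same increments as $h$ on each unit triangle where all three increments of $h$ are integers.
\end{theorem}
\begin{proof}
Part (1) is due to Knutson and Tao \cite{KT}, and part (2) to Karzanov \cite{Kar}.
\end{proof}

Sums of masses of type $k$ along a line parallel to $e_i$, $i\ne k$, telescope. For a hive, $\nabla_kh$ is nondecreasing along $e_i$ and $e_j$, and therefore nonincreasing along $e_k$. In particular, a hive on a triangle attains $|\nabla h|$ on the boundary.

The difference $D_kh(p)-D_kh(p-e_k)=\nabla_0\nabla_1\nabla_2h(p)$ does not depend on $k$. Conversely, on a convex region any numbers on edges with this property are the masses of a function, unique up to an affine one. Indeed, the property says that the prescribed jumps of the gradient around $p$ add up to zero.

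It is convenient to read this relation dynamically. Call the lattice lines parallel to $e_0$ {\it rows}, with $e_0$ pointing to the left. At a vertex $p$, let $a,b$ be the {\it incoming} masses, those of $[p-e_1,p]$ and $[p,p+e_2]$. Let $a',b'$ be the {\it outgoing} masses, those of $[p,p+e_1]$ and $[p-e_2,p]$. Let $c^{\rm left},c^{\rm right}$ be the masses of the two adjacent edges of the row. Then the relation is
\begin{equation}\label{balance}
a'-a=b-b'=c^{\rm left}-c^{\rm right}.
\end{equation}

Let $\ell_0=x-y$, $\ell_1=y$, $\ell_2=-x$, so that $\ell_k(e_k)=0$. For $s=(s_0,s_1,s_2)\in[0,\infty)^3$ the function $Q_s=-\frac12\sum_k s_k\ell_k^2$ has $D_kQ_s=s_k$. Its integer version is
$$
g_s=-\sum_kf_k(\ell_k),\qquad f_k(0)=0,\quad f_k(j+1)-f_k(j)=\lfloor s_kj\rfloor .
$$
This is an integer hive with $|\nabla(g_s-Q_s)|=O(1)$. Its masses on the line $\ell_k=j$ equal $\lfloor s_kj\rfloor-\lfloor s_k(j-1)\rfloor$.

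\begin{definition}
Let $Z_m(s,\delta)$ be the number of integer hives on $m\Delta$ with $h(0)=0$ and $|\nabla(h-Q_s)|\le\delta m$. Put
$$
\sigma_+(s)=\lim_{\delta\to0}\limsup_{m\to\infty}\frac2{m^2}\log Z_m(s,\delta),
$$
and define $\sigma_-(s)$ in the same way with $\liminf$.
\end{definition}

Any other triangle of size $m$ gives the same limits. So does $Q_s$ plus a linear function, because the linear function can be rounded to an integer one. We show in Section 4 that $\sigma_-=\sigma_+$. The common value $\sigma$ is the {\it entropy}.

\begin{lemma}\label{easy}
(1) For all $C,\eps>0$ there is $\eps'>0$ with the following property. For large $m$, at most $e^{\eps m^2}$ integer hives on $m\Delta$ satisfy $h(0)=0$, $|\nabla h|\le Cm$ and have prescribed masses on all edges of type $0$ outside a given set of at most $\eps'm^2$ edges.

(2) The functions $\sigma_\pm$ are symmetric, upper semicontinuous and nondecreasing in each variable. Moreover,
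$$
0\le\sigma_-(s)\le\sigma_+(s)\le(1+s_0)\log(1+s_0)-s_0\log s_0 .
$$
\end{lemma}
\begin{proof}
A hive is determined by its masses of type $0$ and its values on the sides parallel to $e_1,e_2$. The increments along these sides are monotone, which leaves $e^{O(m)}$ choices. The masses of type $0$ add up to at most $2Cm^2$. There are $\binom{K+S}{K}$ ways to choose $K$ nonnegative integers with sum at most $S$, and (1) follows.

For the hives counted by $Z_m(s,\delta)$ the sum is $(s_0+O(\delta))m^2/2$, which gives the upper bound in (2). Adding $g_r$ to a hive proves monotonicity and nonnegativity. Semicontinuity follows from $Z_m(s',\delta)\le Z_m(s,2\delta)$ for $s'$ near $s$. Symmetry comes from the linear maps permuting $e_0,e_1,e_2$.
\end{proof}

Thus $\sigma_\pm$ vanish on the boundary of $[0,\infty)^3$, and
\begin{equation}\label{above}
\sigma_\pm(s')\to\sigma_\pm(s)\quad\text{as } s'\to s\text{ with } s'_k\ge s_k \text{ for all } k.
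\end{equation}

A {\it continuous hive} is a continuous function $H$ on $\Delta$ such that the three distributions $D_kH=\partial_{e_i}\partial_{e_j}H$ are nonnegative. Its Hessian is $-\sum_k (D_kH)\,\ell_k^2$, so $H$ is concave. The restriction of $N^2H(\cdot/N)$ to the lattice is a hive. The rescaled piecewise linear interpolation of a hive is a continuous hive. By Alexandrov's theorem, for almost every $z$ there is $s=DH(z)\in[0,\infty)^3$ such that $H(z+p)-Q_s(p)$ is affine in $p$ up to $o(|p|^2)$. Set
$$
\cS(H)=\int_\Delta\sigma(DH)\,dx\,dy .
$$
For Lipschitz $H$ this is finite, since $DH$ is integrable and $\sigma(s)\le1+s_0$.

A {\it profile} is a bounded nonincreasing function on $(0,1]$. The profile of a signature of length $N$ is $\bar\la(x)=\la_{\lceil Nx\rceil}/N$. For three profiles, let $\cK(\bl,\bm,\bn)$ be the set of continuous hives with
$$
H(x,0)=\int_0^x\bl,\qquad H(1,x)=H(1,0)+\int_0^x\bm,\qquad H(x,x)=\int_0^x\bn .
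$$
Restricting to fine lattices shows that their Lipschitz constants are bounded in terms of the supremum norms of the profiles. Define
$$
S(\bl,\bm,\bn)=\sup\{\cS(H):H\in\cK(\bl,\bm,\bn)\},\qquad \sup\emptyset=-\infty .
$$

\section{Gluing of hives}

This section is devoted to the following statement.

\begin{theorem}\label{glue}
Let $s\in(0,\infty)^3$, and let $\Delta'$ be a closed triangle in the interior of $\Delta$. There is $\delta>0$ such that the following holds for large $m$. If $h$ and $g$ are hives on $m\Delta$ with $|\nabla(h-Q_s)|\le\delta m$ and $|\nabla(g-Q_s)|\le\delta m$, then some hive on $m\Delta$ coincides with $h$ within distance $2$ of the boundary and with $g+\mathrm{const}$ on $m\Delta'$.
\end{theorem}

For a fixed smooth function $\chi$ and any $f$ we have
\begin{equation}\label{leibniz}
D_k\bigl(\chi(\cdot/m)f\bigr)(p)=\chi(p/m)D_kf(p)+O\bigl(|\nabla f|/m+\max|f|/m^2\bigr).
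\end{equation}
So a smooth interpolation between $h$ and $g$ has masses at least $-O(\delta)$. The difficulty is that many masses of $h$ and $g$ may vanish. The next lemma creates positive masses at one place, at the price of negative masses at another.

Let $W=\{xe_1-ye_2:x,y\ge0,\ x+y\le1\}$, and let $z_0=(e_1-e_2)/20$ be the point of its axis with $\ell_0=1/10$. The part of $W$ where $\ell_0\ge1/2$ is called its {\it far half}.

\begin{lemma}\label{cone}
For $s\in(0,\infty)^3$ there are $\delta,\kappa,C>0$ such that the following holds for large integers $R$. Let $h$ be a hive on the $2$-neighborhood of $RW$ with $|\nabla(h-Q_s)|\le\delta R$. Then there is a function $P$, vanishing outside the interior of $RW$, such that the masses of $h+P$ are at least $-C$ in the far half of $RW$, nonnegative elsewhere, and at least $\kappa$ within distance $\kappa R$ of $Rz_0$.
\end{lemma}
\begin{proof}
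We choose a small $w>0$ and then $\delta\ll w$, both depending only on $s$. By telescoping,
\begin{equation}\label{tele}
\text{a sum of $j$ consecutive masses of type $k$ along $e_i$, $i\ne k$, is $s_kj+O(\delta R)$.}
\end{equation}
Fix an integer $\tau$ with $|\tau-R/10|\le wR$. We redefine the masses on the edges of $RW$ row by row, starting with the row $\ell_0=\tau$. All other masses are kept.

By (\ref{balance}), a step consists in converting some incoming mass from type $a$ to type $b$, or back, at each vertex of $RW$ in the row. Let $c_L,c_R$ be the masses of $h$ on the two edges of the row adjacent to $RW$ from outside. The constraints are that $\sum(a'-a)=c_L-c_R$ and that all masses are nonnegative. The first constraint also holds for $h$. By induction, the totals $\sum a$ and $\sum b$ entering each row of $RW$ are therefore the same as for $h$.

In the row $\tau$, convert the fraction $\theta=s_2/(s_1+s_2)$ of each incoming $a$ on the left two thirds of the row. Convert a fraction $\theta'$ of each incoming $b$ on the right two thirds. By (\ref{tele}), the first constraint gives $\theta'=s_1/(s_1+s_2)+O(\delta)\in(0,1)$. The masses along the row increase from $c_L$ on the left third and decrease to $c_R$ on the right third. On the middle third they equal $\theta s_1\tau/3+O(\delta R)$. So they are nonnegative.

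In a later row with $c_L\ge c_R$, convert the fraction $(c_L-c_R)/\sum b$ of each $b$. This fraction is at most $1$, because $h$ has the same $\sum b$ and nonnegative outgoing masses. The masses along the row then decrease from $c_L$ to $c_R$. If $c_L<c_R$, convert $a$ in the same way. By (\ref{tele}), the fractions used in the rows $\tau<\ell_0\le R/10+wR$ add up to $O(w+\delta)$, which we may assume is less than $1/2$.

Now average the new masses over $\tau$, and consider an edge within distance $wR/10$ of $Rz_0$. If it has type $0$, then for one value of $\tau$ its mass is of order $R$. If it has type $2$, then for each $\tau\le R/10-wR/2$ its line meets the row $\tau$ at a point $p_\tau$ of the middle third, and its mass is at least $\theta a(p_\tau)/2$. By (\ref{tele}), these numbers $a(p_\tau)$ add up to $s_1wR/2+O(\delta R)$. Type $1$ is symmetric. In all cases the average is bounded below by a positive constant.

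The averaged change of masses satisfies (\ref{balance}). Hence it comes from a function $P_0$ on the half-plane $\ell_0\le R$ that vanishes off $RW$ and on its two lateral sides. The totals $\sum a,\sum b$ are $O(R)$, so summing along rows gives $|\nabla P_0|=O(R)$ and $P_0=O(R^2)$. Put $P=\chi(\ell_0/R)P_0$, where $\chi$ is smooth with values in $[0,1]$, equals $1$ up to $0.6$ and vanishes after $0.9$. The bound in the far half follows from (\ref{leibniz}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{glue}]
Adding constants, we may assume that $h-Q_s$ and $g-Q_s$ are $O(\delta m^2)$. We identify subsets of $\Delta$ with their dilations by $m$. Let $U$ be an open annulus with smooth boundary that separates $\Delta'$ from $\partial\Delta$ and has positive distance from both. Interpolate between $g$ inside and $h$ outside by a smooth cutoff whose transition zone is a compact subset of $U$. Call the result $h^*$. Then $|\nabla(h^*-Q_s)|=O(\delta m)$. The masses of $h^*$ are at least $-O(\delta)$ in the transition zone and nonnegative elsewhere.

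Let $z\in\partial U$. Rotate $W$ by a multiple of $60^\circ$ so that its axis is within $30^\circ$ of the inner normal to $U$ at $z$. Such rotations preserve the lattice and permute the $s_k$. Shrink $W$ and translate it so that $z_0$ goes to $z$. Every ray of $W$ is within $60^\circ$ of the normal, so the far half lies strictly on the inner side of the tangent line. If the copy of $W$ is small enough, its far half lies in $U$, and the whole copy avoids $\Delta'$, $\partial\Delta$ and the transition zone. We apply Lemma \ref{cone} to $h^*$ in this copy, after rounding its apex and size to the lattice.

Finitely many of the resulting discs of positive mass cover $\partial U$. Let $h_1$ be the average of the corresponding functions $h^*+P$. There are a small open neighborhood $V$ of $\partial U$ and constants $\kappa',C'>0$, all independent of $\delta$, such that the masses of $h_1$ are at least $\kappa'$ on $V$, at least $-C'$ on $U\setminus V$, and nonnegative elsewhere.

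Let $\chi$ be a smooth function with values in $[0,1]$ and $\{\chi>0\}=U$. Put $h_2=(1-\chi)h^*+\chi Q_s$. By (\ref{leibniz}), its masses are at least $-O(\delta)$ on $V$, at least $\kappa''-O(\delta)$ on the compact set $U\setminus V$ for some $\kappa''>0$, and nonnegative elsewhere. Choose $\eps>0$ with $\eps C'<(1-\eps)\kappa''$. For small $\delta$, the function $\eps h_1+(1-\eps)h_2$ is the required hive.
\end{proof}

\begin{corollary}\label{insert}
For $s\in(0,\infty)^3$ and $\eps>0$ there is $\delta>0$ such that the following holds for large $m$. Let $h$ be a hive on a triangle of size $m$ with $|\nabla(h-Q_s-\ell)|\le\delta m$ for some linear function $\ell$. Then there are at least $e^{-\eps m^2}Z_m(s,\delta)$ hives that coincide with $h$ within distance $2$ of the boundary, have integer increments on a fixed inner triangle, and are distinguished by these increments.
\end{corollary}
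\begin{proof}
Take the hives counted by $Z_m(s,\delta)$, add an integer rounding of $\ell$, and glue them into $h$ by Theorem \ref{glue}. If $\Delta'$ is close enough to $\Delta$, then by Lemma \ref{easy}(1) at most $e^{\eps m^2}$ of them have the same increments on $m\Delta'$.
\end{proof}

\section{Integer hives as a solvable model}

\subsection{The formula for the entropy}

We first introduce the functions that enter the answer. For a point $(t,\theta,\theta')$ of the box $\Pi=[0,1]\times[0,\pi]^2$ put $\xi=\sqrt te^{\ii\theta}$, $\eta=\sqrt te^{\ii\theta'}$, and
$$
\omega_0=\frac\theta\pi,\quad \omega_k=\frac{\Im\xi^k}{\pi k},\qquad
\omega'_0=\frac{\theta'}\pi,\quad \omega'_k=\frac{\Im\eta^k}{\pi k}\qquad(k\ge1).
$$
Consider power series $u(x)=\sum_{k\ge0}u_kx^k$ and $v(y)=\sum_{k\ge0}v_ky^k$ with square summable coefficients such that
\begin{equation}\label{system}
u_k=\sum_{l\ge0}\omega'_{k+l}v_l,\qquad v_k=\sum_{l\ge0}\omega_{k+l}u_l\qquad(k\ge1).
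\end{equation}
The numbers $\omega_k$, $k\ge1$, are Fourier coefficients of the Poisson integral of $\mathbf 1_{[-\theta,\theta]}-\frac12$. So the Hankel matrix $[\omega_{k+l}]_{k,l\ge1}$ has norm at most $1/2$, and likewise for $\omega'$. Hence (\ref{system}) has a unique solution for each $w=(u_0,v_0)\in\mathbb C^2$, given by the Neumann series. The Hankel matrices are strongly continuous on $\Pi$. So the solution is continuous on $\Pi$ in the $\ell^2$ norm, and it is real analytic in the interior. Define a real $2\times2$ matrix $M=M(t,\theta,\theta')$ by
$$
Mw=\Bigl(\sum_{l\ge0}\omega_lu_l,\ \sum_{l\ge0}\omega'_lv_l\Bigr).
$$

For $t>0$ let
$$
d\rho(x)=\frac{u(x)\,dx}{2\pi\ii x},\qquad d\rho'(y)=\frac{v(y)\,dy}{2\pi\ii y}.
$$
These forms are integrated from $\bar\xi$ to $\xi$ and from $\bar\eta$ to $\eta$, along paths in the unit disc that avoid $(-1,0]$. Then (\ref{system}) says that $u_k=\int y^kd\rho'$ and $v_k=\int x^kd\rho$ for $k\ge1$, while $Mw=(\int d\rho,\int d\rho')$.

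\begin{theorem}\label{entropy}
We have $\sigma_-=\sigma_+$ on $[0,\infty)^3$. If $0<s_0<\min(s_1,s_2)$, then there is exactly one point of $\Pi$ at which $M$ is the inverse of
$$
J(s)=\begin{pmatrix}1+s_0+s_1&-s_0\\-s_0&1+s_0+s_2\end{pmatrix}.
$$
This point is interior and depends analytically on $s$. Take the solution of (\ref{system}) at this point with $(u_0,v_0)=(1+s_1,1+s_2)$. Then
\begin{equation}\label{formula}
\sigma(s)=E-s_0L,\qquad E=\sum_{k\ge1}\frac{u_kv_k}k,\qquad L=\int\log x\,d\rho+\int\log y\,d\rho' .
\end{equation}
\end{theorem}

By symmetry and (\ref{above}), this determines $\sigma$ everywhere. Note that $E=-\iint\log(1-xy)\,d\rho\,d\rho'$.

\begin{corollary}\label{closed}
Formula (\ref{diag}) holds for all $s>0$.
\end{corollary}

\textbf{Remark.} In the language of square--triangle tilings, mean masses $s$ correspond to $s_0+s_1+s_2$ squares and $2+2(s_0s_1+s_0s_2+s_1s_2)$ triangles per vertex of the hive. The twelvefold symmetric phase is $s_k=1/\sqrt3$, with $2+\sqrt3$ vertices of the tiling per vertex of the hive. This explains the factor in the Introduction. We do not prove that this phase has the largest entropy per unit area of the tiling.

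Throughout this section $\alpha=1+s_1$ and $\beta=1+s_2$, with $s_1,s_2>0$.

\subsection{The linear system}

\begin{lemma}\label{local}
The matrix $M$ is symmetric. It defines a local diffeomorphism from the interior of $\Pi$ to the space of real symmetric matrices.
\end{lemma}
\begin{proof}
For two solutions of (\ref{system}), with data $w$ and $w^*$,
$$
w\cdot Mw^*=\sum_{k,l\ge0}\bigl(\omega_{k+l}u_ku^*_l+\omega'_{k+l}v_kv^*_l\bigr)-\sum_{k\ge1}\bigl(u_kv^*_k+v_ku^*_k\bigr).
$$
This is symmetric. By (\ref{system}), it is also stationary in the coefficients with $k\ge1$. Allow for a moment $|\xi|\ne|\eta|$. For real $w$ we obtain
$$
d(w\cdot Mw)=\frac1\pi\Im\bigl(u(\xi)^2d\log\xi+v(\eta)^2d\log\eta\bigr).
$$
The change $(\xi,\eta)\mapsto(r\xi,\eta/r)$ only rescales the arguments of $u,v$ and preserves $M$. Hence $\Im u(\xi)^2=\Im v(\eta)^2$. The complex span of the three partial derivatives of $w\cdot Mw$ therefore contains the quadratic forms $u(\bar\xi)^2$, $u(\xi)^2$, $v(\eta)^2$ in $w$. It suffices to show that the linear forms $u(\bar\xi),u(\xi),v(\eta)$ are pairwise independent.

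For $x,x_0$ in the unit disc, (\ref{system}) gives
$$
u(x)-u(x_0)=-\frac1{2\pi\ii}\int_{y=\bar\eta}^{y=\eta} v(y)\,d_z\log\frac{z-x}{z-x_0},\qquad z=1/y,
$$
and there is a similar formula for $v$. These formulas are invariant under M\"obius maps applied to $x$ and $z$ together. The points $\bar\xi,\xi,1/\bar\eta,1/\eta$ lie in this cyclic order on a circle or a line. The arc between the first two lies inside the unit disc, and the arc between the last two lies outside. Send the four points to real points $z_1<z_2<z_3<z_4$, and put $\hat v=\ii v$. In the new coordinate
\begin{align*}
u(x)&=u(z_1)+\frac1{2\pi}\int_{z_3}^{z_4}\Bigl(\frac1{z-x}-\frac1{z-z_1}\Bigr)\hat v(z)\,dz,& x&\in[z_1,z_2],\\
\hat v(z)&=\hat v(z_4)+\frac1{2\pi}\int_{z_1}^{z_2}\Bigl(\frac1{z-x}-\frac1{z_4-x}\Bigr)u(x)\,dx,& z&\in[z_3,z_4].
\end{align*}
Both expressions in parentheses lie between $0$ and $1/(z-x)$. By Hilbert's inequality, both operators have norm at most $1/2$ in $L^2$.

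Take any nonzero solution with $u(z_1)=0$. Then $\hat v(z_4)\ne0$, and we may assume $\hat v(z_4)=1$. The Neumann series has nonnegative terms, so $u(z_2)>0$ and $\hat v(z_3)>0$. Thus the form $u(\bar\xi)$ is independent of each of $u(\xi)$, $v(\bar\eta)$, $v(\eta)$. By conjugation, $u(\xi)$ is independent of $v(\eta)$.
\end{proof}

Let $\Gamma\subset\Pi$ be the compact set on which $M(\alpha,\beta)=(1,1)$, and put
$$
\gamma(r)=\frac r{\alpha\beta+r(\alpha+\beta)} .
$$
The symmetric matrices that send $(\alpha,\beta)$ to $(1,1)$ form a line with coordinate $M_{12}$. The matrix $J(s)^{-1}$ is the point of this line with $M_{12}=\gamma(s_0)$.

\begin{lemma}\label{global}
(1) At the points of $\Gamma$ with $t=1$, the entry $M_{12}$ equals $\gamma(s_1)$ or $\gamma(s_2)$.

(2) On $\Gamma$, the entry $M_{12}$ takes each value in $[0,\gamma(\min(s_1,s_2)))$ exactly once. The value $0$ is taken at $p_*=(0,\pi/\alpha,\pi/\beta)$, and the others at interior points of $\Pi$.

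(3) If $s_1=s_2$, the value $\gamma(s_1)$ is not taken on $\Gamma$ at an interior point of $\Pi$.
\end{lemma}
\begin{proof}
(1) By symmetry assume $\theta\le\theta'$. On the unit circle let $\chi,\chi'$ be the indicators of $|\arg z|<\theta$ and $|\arg z|<\theta'$, so that $\chi\chi'=\chi$. Write $\tilde f(z)=f(1/z)$. For $t=1$ the system (\ref{system}) says that
\begin{equation}\label{hardy}
u^\circ=\tilde u-\chi'v\quad\text{and}\quad v^\circ=\tilde v-\chi u\quad\text{have no negative Fourier modes.}
\end{equation}
Their constant terms are $u_0-(Mw)_2$ and $v_0-(Mw)_1$.

Take $w=(\alpha,\beta)$ and put $u_*=u^\circ+v$, $v_*=-v^\circ$. Direct substitution gives
$$
\tilde u_*-\chi'v_*=u+v^\circ,\qquad \tilde v_*-\chi u_*=-v .
$$
So $(u_*,v_*)$ is again a solution. Its constant terms show that $M(\alpha+\beta-1,1-\beta)=(1,0)$. Together with $M(\alpha,\beta)=(1,1)$, this gives $M_{12}=\gamma(s_2)$.

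(2), (3) On the other five faces of $\Pi$, either all $\omega_k$ or all $\omega'_k$ with $k\ge1$ vanish, so $M_{12}=0$. By Lemma \ref{local}, the function $M_{12}:\Gamma\to\R$ is a local homeomorphism at interior points. Hence it is a finite covering over each component of $\R\setminus\{0,\gamma(s_1),\gamma(s_2)\}$. Over the two unbounded components the covering is empty. This proves (3), and shows that $M_{12}\ne0$ at interior points of $\Gamma$.

At a point of $\Gamma$ with $M_{12}=0$ we have $M=\operatorname{diag}(1/\alpha,1/\beta)$. If $\theta\in\{0,\pi\}$ then $M_{11}\in\{0,1\}$, and similarly for $\theta'$. So this point has $t=0$ and equals $p_*$. Near $p_*$ the matrix $M$ is an even analytic function of $\sqrt t$, and
$$
M_{11}=\frac\theta\pi+O(t),\qquad M_{22}=\frac{\theta'}\pi+O(t),\qquad M_{12}=\frac{t\sin\theta\sin\theta'}{\pi^2}+O(t^2).
$$
By the inverse function theorem, small positive values of $M_{12}$ are taken exactly once on $\Gamma$. So the covering over $(0,\gamma(\min(s_1,s_2)))$ has one sheet.
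\end{proof}

The point of $\Pi$ in Theorem \ref{entropy} therefore exists, is unique and is analytic in $s$. We regard $E$ and $L$ as functions of $s$. Put
$$
U(x)=\alpha\log x+\sum_{k\ge1}\frac{u_kx^k}k=\alpha\log x-\int\log(1-xy)\,d\rho'(y).
$$
Then $d\rho=dU/(2\pi\ii)$. Since $\int d\rho=1$, we have $U(\xi)=U_0+\pi\ii$ and $U(\bar\xi)=U_0-\pi\ii$ with a real $U_0$. Define $V$ and $V_0$ from $v$ in the same way.

\begin{lemma}\label{thermo}
$\partial E/\partial s_0=s_0\,\partial L/\partial s_0$.
\end{lemma}
\begin{proof}
Let a dot denote $\partial/\partial s_0$, and put $u^*=\dot U_0-\dot U$, $v^*=\dot V-\dot V_0$. These are power series. Let $f$ be a fixed analytic function. We differentiate $\int f\,dU$ and integrate by parts. The boundary terms cancel because $U'(\xi)\dot\xi=u^*(\xi)$, and we get
$$
\frac{\partial}{\partial s_0}\int f\,d\rho=\frac1{2\pi\ii}\int u^*df,\qquad
\frac{\partial}{\partial s_0}\int f\,d\rho'=-\frac1{2\pi\ii}\int v^*df .
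$$
Taking $f(x)=x^k/k$ shows that $(u^*,v^*)$ solves (\ref{system}). Write $Mw^*=(m_1,m_2)$. Taking $f=\log$ gives $\dot L=m_1-m_2$.

Evaluating $\sum_{k,l\ge0}\omega_{k+l}u_ku^*_l$ in two ways gives $\alpha m_1+\sum_{k\ge1}u_kv_k^*=u_0^*+\sum_{k\ge1}u_k^*v_k$. Therefore
$$
\dot E=\sum_{k\ge1}(u_kv^*_k-u^*_kv_k)=u^*_0-\alpha m_1 .
$$
Finally, $w^*=J(s)(m_1,m_2)$, so $u_0^*-\alpha m_1=s_0(m_1-m_2)$.
\end{proof}

\subsection{The transfer matrix}

Consider integer hives whose masses are $n$-periodic along the rows, $n\ge3$. The {\it state} of a row is the list $(a_i,b_i)_{i\in\Z/n\Z}$ of incoming masses. The totals $A=\sum a_i$ and $B=\sum b_i$ are conserved. We assume that $A,B\ge1$ and that $B$ is coprime to $n$. Let $c_i$ be the mass to the left of the $i$th vertex. By (\ref{balance}),
$$
a_i'=a_i+c_i-c_{i+1},\qquad b_i'=b_i-c_i+c_{i+1},
$$
and the state of the next row is $(a'_i,b'_{i+1})_i$. For $0<q<1$ define
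$$
(\T\psi)(a,b)=\sum_{c\in\Z_{\ge0}^n:\ a',b'\ge0}q^{|c|}\,\psi\bigl((a'_i,b'_{i+1})_i\bigr),\qquad |c|=\sum_i c_i .
$$

This finite matrix is irreducible. To see this, think of $A+B$ particles on $\Z/n\Z$. The step $c=0$ moves all $b$-particles by $-1$. Combining such steps with a step where $|c|=1$, we can move any $a$-particle by $1$ together with any $b$-particle by $-1$. Since $B$ is coprime to $n$, these moves generate $(\Z/n\Z)^{A+B}$.

Let $\Lambda$ be the spectral radius of $\T$, and put $F_n(\log q)=n^{-1}\log\Lambda$. The entries of the powers of $\T$ are log-convex in $\log q$, so $F_n$ is convex. The row sums show that $0\le F_n(\log q)\le-\log(1-q)$.

\begin{proposition}\label{bethe}
Let $x_1,\dots,x_n$ and $y_1,\dots,y_n$ be two lists of distinct points of the open unit disc, with $\prod x_i=X^n$ and $\prod y_j=Y^n$, where $X,Y>0$. Suppose that for some $\mathsf a,\mathsf b>0$
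\begin{equation}\label{BE}
x_i^{n+A}=(-1)^{n-1}\mathsf a\prod_j(1-x_iy_j),\qquad y_j^{n+B}=(-1)^{n-1}\mathsf b\prod_i(1-x_iy_j).
\end{equation}
Then $\T$ with $q=XY$ has the eigenvalue $\prod_{i,j}|1-x_iy_j|^{-1/n}$.
\end{proposition}
\begin{proof}
Encode a state by integer sequences $k,l$ with $a_i=k_i-k_{i+1}-1$ and $b_i=l_{i+1}-l_i-1$. Thus $k_{i+n}=k_i-n-A$ and $l_{i+n}=l_i+n+B$. Write $l^+_i=l_{i+1}$. The next state is then encoded by $(k+c,(l+c)^+)$. For any integer sequences with these two periodicity properties put
$$
\Phi_{>}(k,l)=\operatorname{Alt}\Bigl[\prod_{i>j}(1-x_iy_j)\prod_{i=1}^nx_i^{k_i}y_i^{l_i}\Bigr],
$$
where $\operatorname{Alt}$ antisymmetrizes separately in the $x$'s and in the $y$'s. Define $\Phi_\ge$ in the same way with the product over $i\ge j$. Permuting the variables cyclically and using (\ref{BE}), we get
\begin{equation}\label{shift}
\Phi_>(k,l^+)=\mathsf b\,\Phi_\ge(k,l),\qquad \Phi_\ge(k^+,l)=\mathsf a^{-1}\Phi_>(k,l).
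\end{equation}
In particular, a simultaneous shift of $k$ and $l$ multiplies $\Phi_\ge$ by a constant.

We claim that
\begin{equation}\label{sum}
\sum_{c\ge0:\ a',b'\ge0}\Phi_\ge(k+c,l+c)=\Phi_>(k,l).
\end{equation}
Without the conditions $a',b'\ge0$ this is the summation of $n$ geometric series. Since $a_i'+b_i'\ge0$, the indicator of the conditions is $\prod_i(1-\mathbf 1_{a'_i<0}-\mathbf 1_{b'_i<0})$. Expand the product and consider a term other than $1$. It imposes some inequalities $c_{i+1}>c_i+a_i$ and $c_i>c_{i+1}+b_i$. Draw each of them as an arrow on $\Z/n\Z$ pointing to the larger variable.

If the arrows form an oriented cycle, the inequalities are inconsistent. Otherwise some index $j$ has an incoming arrow and no outgoing one. After a simultaneous shift we may assume $1<j<n$. For fixed $c_i$, $i\ne j$, the conditions on $c_j$ read $c_j\ge c^*$. Summation over $c_j$ cancels the factor $1-x_jy_j$ and sets $c_j=c^*$. At this value either $x_{j-1},x_j$ or $y_j,y_{j+1}$ have equal exponents. The remaining product is symmetric in each of these two pairs, so $\operatorname{Alt}$ gives zero. This proves (\ref{sum}).

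The function
\begin{equation}\label{psi}
\psi=X^{-(k_1+\dots+k_n)}\,Y^{-(l_1+\dots+l_n)}\,\Phi_>(k,l)
\end{equation}
depends only on the state. By (\ref{shift}) and (\ref{sum}), $\T\psi=\mathsf bY^{-n-B}\psi$. Multiplying the second equations in (\ref{BE}) identifies the eigenvalue.

It remains to see that $\psi\ne0$. Take $k_i=-i$ and $l_i=i$ for $1\le i\le n$. Inside $\operatorname{Alt}$ the exponent of $x_i$ lies in $[-i,-1]$. These exponents are distinct only for the constant term of $\prod_{i>j}(1-x_iy_j)$. So $\Phi_>=\det[x_j^{-i}]\det[y_j^i]\ne0$ at this state.
\end{proof}

We now construct solutions of (\ref{BE}). For $y_j$ in the unit disc put
$$
\varphi(x)=x\prod_j(1-xy_j)^{-1/(n+A)},\qquad \vartheta_i=\frac{\pi(2i-n-1)}{n+A}.
$$
We have $\Re\frac z{1-z}>-\frac12$ for $|z|<1$. Hence $\Re(x\varphi'/\varphi)>\frac12$, and $\varphi$ is starlike and univalent in the unit disc. Define $\varphi^\sharp$ and $\vartheta^\sharp_j$ symmetrically, from the $x_i$ and $B$. Call $(x,y)$ a {\it solution of level} $t\in(0,1)$ if $x_{n+1-i}=\bar x_i$, $y_{n+1-j}=\bar y_j$ and, for some $r,r^\sharp>0$,
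\begin{equation}\label{level}
\varphi(x_i)=re^{\ii\vartheta_i},\qquad \varphi^\sharp(y_j)=r^\sharp e^{\ii\vartheta^\sharp_j},\qquad \max|x_i|=\max|y_j|=\sqrt t .
\end{equation}
Such $(x,y)$ satisfies the hypotheses of Proposition \ref{bethe}. In the variables $\hat x=x/\sqrt t$, $\hat y=y/\sqrt t$ the definition extends to $t=0$. The only solution of level $0$ is $\hat x_i=e^{\ii\vartheta_i}$, $\hat y_j=e^{\ii\vartheta_j^\sharp}$.

\begin{proposition}\label{perron}
For every $t_0\in(0,1)$ there is a compact connected set $\mathcal C_n$ of solutions $(t,\hat x,\hat y)$ on which $t$ takes all values in $[0,t_0]$. At each point of $\mathcal C_n$ with $t>0$, the eigenvalue of Proposition \ref{bethe} is the spectral radius $\Lambda$.
\end{proposition}
\begin{proof}
Let $K$ be the compact convex set of pairs $(\hat x,\hat y)$ of lists in the closed unit disc with the above conjugation symmetry. Given $t$ and $\hat y$, let $r$ be the largest number such that all $re^{\ii\vartheta_i}$ lie in $\varphi(\{|x|\le\sqrt t\})$. Define a new list by $\hat x_i=\varphi^{-1}(re^{\ii\vartheta_i})/\sqrt t$. Define a new $\hat y$ from the old $\hat x$ in the same way. Since $\varphi$ is strictly starlike, this is a continuous map $[0,t_0]\times K\to K$. Its fixed points are the solutions. Browder's theorem \cite{Br} says that the fixed point set of any such map has a connected component projecting onto $[0,t_0]$. Let $\mathcal C_n$ be this component.

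Divide (\ref{psi}) by its value at the state $k_i=-i$, $l_i=i$. The result is continuous on $\mathcal C_n$, including the point with $t=0$. It is real, because conjugation permutes the roots. At $t=0$ it is proportional to
$$
\prod_{i<j}\sin\frac{\pi(k_i-k_j)}{n+A}\,\sin\frac{\pi(l_j-l_i)}{n+B},
$$
so it is strictly positive there. The subset of $\mathcal C_n$ on which it is strictly positive is open. This subset is also closed, since a nonzero nonnegative eigenvector of an irreducible matrix is strictly positive. So the eigenvector is positive on all of $\mathcal C_n$, and the Perron--Frobenius theorem applies.
\end{proof}

\subsection{The limit of the Bethe roots}

\begin{proposition}\label{free}
Let $0<s_0<\min(s_1,s_2)$. If $n\to\infty$ with $A/n\to s_1$ and $B/n\to s_2$, then $F_n(L(s))\to E(s)$.
\end{proposition}
\begin{proof}
To a solution assign the point $(t,\arg\hat x_n,\arg\hat y_n)\in\Pi$. Suppose that along some sequence these points converge. If $t\to0$, the limit is $p_*$. We show that if the limit has $0<t<1$, then it lies in $\Gamma$, and $\log q$ and $F_n(\log q)$ converge to the values of $L$ and $E$ given at this point by (\ref{formula}).

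Pass to a subsequence along which the empirical measures of the $x_i$ and of the $y_j$ converge to probability measures $\rho,\rho'$, and the numbers $r,r^\sharp$ converge. Their limits are positive by (\ref{level}). The functions $\varphi$ converge to the univalent function $e^{U/\alpha}$, where
$$
U(x)=\alpha\log x-\int\log(1-xy)\,d\rho'(y).
$$
By (\ref{level}), the $x_i$ fill the arc $\varphi^{-1}(re^{\ii\vartheta})$, $|\vartheta|\le\pi/\alpha$, uniformly in $\vartheta$. In other words, $d\rho=dU/(2\pi\ii)$ on this arc. Since $\varphi$ is real and univalent, the half of the arc with $\vartheta>0$ lies in the upper half-plane. Let $\xi$ be its endpoint, and define $V$ and $\eta$ likewise. Then $u=xU'$ and $v=yV'$ satisfy $u_k=\int y^kd\rho'$ and $v_k=\int x^kd\rho$ for $k\ge1$, with $(u_0,v_0)=(\alpha,\beta)$ and $\int d\rho=\int d\rho'=1$. Also $\log q\to L$ and $F_n(\log q)\to E$, by Propositions \ref{bethe} and \ref{perron}.

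It remains to check that $|\xi|=|\eta|=\sqrt t$, that is, that the modulus on each arc is largest at the endpoints. Along the first arc $d\log|x|/d\vartheta=\alpha\Im u/|u|^2$. So it suffices to prove that $\Im u\ge0$ in the upper half of the unit disc. Put
$$
g(x)=\frac1{2\pi\ii}\int_{\bar\eta}^\eta\frac{x\,dy}{1-xy}=\frac1{2\pi\ii}\log\frac{1-x\bar\eta}{1-x\eta},\qquad
G(x,z)=\frac{x+z}2\cdot\frac{g(x)-g(z)}{x-z}.
$$
Substitute $v(y)=\beta-1+\int(1-zy)^{-1}d\rho(z)$ into $u(x)=\alpha+\frac1{2\pi\ii}\int_{\bar\eta}^\eta\frac{xv(y)\,dy}{1-xy}$. Since $\rho$ is invariant under conjugation, we get
$$
u(x)=\text{real constant}+\Bigl(\beta-\frac12\Bigr)g(x)+\frac12\int\bigl(G(x,z)+G(x,\bar z)\bigr)d\rho(z).
$$
Let $x=e^{\ii\phi}$ with $0<\phi<\pi$. Then $\Im g(x)>0$. The number
$$
xg'(x)=\frac{\Im\eta}{\pi\,(x^{-1}-2\Re\eta+|\eta|^2x)}
$$
also has positive imaginary part, so $\Re g(e^{\ii\phi})$ is an increasing function of $\cos\phi$. For $z=e^{\ii\phi'}$ we have $(x+z)/(x-z)=-\ii\cot\frac{\phi-\phi'}2$, and therefore
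$$
\Im\bigl(G(x,z)+G(x,\bar z)\bigr)=\sin\phi\;\frac{\Re g(e^{\ii\phi})-\Re g(e^{\ii\phi'})}{\cos\phi-\cos\phi'}\ge0 .
$$
The left side is harmonic in $z$, so it is nonnegative for all $|z|\le1$. As $\rho$ is a positive measure, $\Im u\ge0$ on the upper semicircle. On the diameter $\Im u=0$, and the maximum principle gives the assertion.

To finish, use Lemma \ref{global}(1) to choose $t_0<1$ such that $M_{12}>\gamma(s_0)$ at all points of $\Gamma$ with $t=t_0$. Every subsequence has a further subsequence along which the images of $\mathcal C_n$ in $\Pi$ converge in the Hausdorff metric. The limit is a connected subset of $\Gamma$ that contains $p_*$ and a point with $t=t_0$. So it contains the unique point of $\Gamma$ with $M_{12}=\gamma(s_0)$. This gives numbers $L_n\to L(s)$ with $F_n(L_n)\to E(s)$. The $F_n$ are convex and locally uniformly bounded, so we may replace $L_n$ by $L(s)$.
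\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
Fix $0<s_0<\min(s_1,s_2)$, and put $L=L(s)$, $q=e^L$. Note that $q<1$, since $XY\le t_0$ in the preceding proof. For every large $n$ choose $A,B$ as in Proposition \ref{free}. For instance, $B$ can be a prime not dividing $n$.

\emph{Upper bound.} The integer hive $g=g_{(s_0,A/n,B/n)}$ has masses that are $n$-periodic along the rows. Cut the parallelogram spanned by $-ne_0$ and $Rne_1$ into $2R$ triangles of size $n$. For large $n$, Corollary \ref{insert} applies to $g$ on each of them. We make the insertions independently and apply Theorem \ref{known}(2). This gives at least $(e^{-\eps n^2}Z_n(s,\delta))^{2R}$ different integer hives that coincide with $g$ near the boundary of the parallelogram.

Extending their masses periodically, we obtain different paths of $\T$ of length $Rn+1$ between two fixed states. By telescoping, their total mass of type $0$ is that of $g$, namely $s_0Rn^2+O(n)$. Letting $R\to\infty$ gives
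$$
\frac2{n^2}\log Z_n(s,\delta)-2\eps+s_0L\le F_n(L).
$$
By Proposition \ref{free}, $\sigma_+(s)\le E-s_0L$.

\emph{Lower bound.} Assume first that $\partial L/\partial s_0\ne0$ at $s$. By Proposition \ref{free} and Lemma \ref{thermo}, the convex functions $F_n$ converge near $L$ to a function whose derivative at $L$ is $s_0$. Hence $r=(F_n'(L),A/n,B/n)$ tends to $s$.

Fix $n$, and let $\psi$ be the positive eigenvector of $\T$. Consider the Markov chain that makes the step $c$ with probability $q^{|c|}\psi(\text{new state})/(\Lambda\psi(\text{old state}))$. The stationary mean of $|c|$ is $d\log\Lambda/d\log q=nr_0$. Run the chain for $m-1$ steps from a fixed state, with $m\to\infty$. By the ergodic theorem, with probability tending to $1$ the sum of $|c|$ over the first $j$ steps is $jnr_0+o(m)$ for all $j<m$. Each such path has probability $\exp(nm(r_0L-F_n(L))+o(m))$. So there are at least $\exp(nm(F_n(L)-r_0L)-o(m))$ such paths.

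Fix integer values on the first two rows, compatible with the initial state. Then each path gives an integer hive $h$ on the strip $0\le\ell_0\le m$. Along a row, $\nabla_1(h-Q_r)$ and $\nabla_2(h-Q_r)$ are periodic with oscillation $O(n)$. From one row to the next their averages change by $\pm(|c|/n-r_0)$. Hence $|\nabla(h-Q_r)|=o(m)$.

The values of $h$ on two adjacent lines parallel to $e_1$ are determined by two monotone integer sequences of increments, of length and range $O(m)$. There are at most $e^{Cm}$ possibilities, with $C$ independent of $n$. Keep only the hives that realize the most frequent one. The function $h(p+ne_0)-h(p)$ is affine and is the same for all our hives. So the hives we kept also agree on all translates of the two lines by multiples of $ne_0$.

Every mass involves at most three consecutive lines. We may therefore choose one of these hives independently in each period and still get a hive. Do this on the parallelogram spanned by $-me_0$ and $me_1$. It contains $m/n-O(1)$ periods and consists of two triangles of size $m$. We obtain
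$$
\sigma_-(r)\ge F_n(L)-r_0L-C/n .
$$
Letting $n\to\infty$ and using upper semicontinuity gives $\sigma_-(s)\ge E-s_0L$.

As $s_0\to0$, the corresponding point of $\Gamma$ tends to $p_*$, and $L=\log t+O(1)\to-\infty$. So $L$ is a nonconstant analytic function of $s_0$. We have therefore proved $\sigma_-=\sigma_+=E-s_0L$ on a dense subset of $\{0<s_0<\min(s_1,s_2)\}$. The theorem follows from (\ref{above}) and symmetry.
\end{proof}

\subsection{The symmetric line}

\begin{proof}[Proof of Corollary \ref{closed}]
By (\ref{above}), $\sigma(s,s,s)$ is the limit of $\sigma(s+\eps,s+2\eps,s+2\eps)$ as $\eps\downarrow0$. By uniqueness, the corresponding points of $\Pi$ have $\theta=\theta'$. Any limit point has $M=J(s,s,s)^{-1}$. By Lemma \ref{global}(3) it is not interior. Since $M_{12}\neq0$, it has $t=1$ and $0<\theta<\pi$. The quantities $E$ and $L$ are continuous in the $\ell^2$ norm of $u,v$, so we may evaluate (\ref{formula}) at this point.

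Put $\vartheta=\theta/6$ and
$$
b(x)=\frac\ii6\log\frac{1-xe^{-\ii\theta}}{1-xe^{\ii\theta}},\qquad\text{so that}\quad x=\frac{\sin3b}{\sin(3b-\theta)} .
$$
In the notation of (\ref{hardy}), $b+\tilde b=2\vartheta-\pi\chi/3$ on the unit circle. It follows that the square integrable functions $u=v=C\cos(\pi/3-\vartheta+b)$ satisfy $\tilde u-\chi v=C\cos(\pi/3+\vartheta-b)$. So they solve (\ref{system}). The conditions $u_0=1+s$ and $\int d\rho=1$ become $C\cos(\pi/3-\vartheta)=1+s$ and $C\cos(\pi/3+\vartheta)=s$. Equivalently,
$$
C\cos\vartheta=2s+1,\qquad \cot\vartheta=\sqrt3\,(2s+1).
$$

Since $\int U\,d\rho=U_0$, we have $E=U_0-(1+s)L/2$. Thus $\sigma(s,s,s)=U_0-(1+3s)L/2$, where
$$
U_0=\Re\int_0^\xi(u-1-s)\frac{dx}x,\qquad -\frac L2=\lim_{x\to-\infty}\bigl(\Re U(x)-s\log|x|\bigr).
$$
The points $x=0,\ \xi,\ -\infty$ correspond to $b=0,\ -\ii\infty,\ 2\vartheta$. Both integrals are elementary, because
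\begin{gather*}
\frac{dx}x=\sum_{j=-1}^1\Bigl(\cot\bigl(b+\tfrac{\pi j}3\bigr)-\cot\bigl(b-2\vartheta+\tfrac{\pi j}3\bigr)\Bigr)db,\\
\int\cos(b-p)\cot(b-p')\,db=\cos(p-p')\log\tan\frac{b-p'}2+\cos(b-p).
\end{gather*}
With $K=\log(6\sqrt3/\sin\theta)$, $T_0=\log\tan\vartheta$ and $T_\pm=\log\tan(\pi/6\pm\vartheta)$, the result is
\begin{align*}
U_0&=(s+1)K+sT_0-(s+1)T_++(2s+1)T_-,\\
-L/2&=(2s+1)(K+T_0)+sT_++(s+1)T_- .
\end{align*}
Hence
$$
\sigma(s,s,s)=(6s^2+6s+2)(K+T_0)-T_0+(3s^2-1)T_++(3s^2+6s+2)T_- .
$$
We obtain (\ref{diag}) by substituting $e^{-T_0}=\sqrt3(2s+1)$ and
$$
e^{T_+}=\frac{\sqrt3(s+1)}{3s+1},\qquad e^{T_-}=\frac{\sqrt3\,s}{3s+2},
$$
$$
e^{K+T_0}=\frac{4(3s^2+3s+1)^3}{\sqrt3\,s(s+1)(2s+1)^2(3s+1)(3s+2)} .
$$
\end{proof}

\section{Limits}

\subsection{Individual coefficients}

We can now state the main theorem of the paper.

\begin{theorem}\label{main}
For all $C,\eps>0$ there is $N_0$ with the following property. Let $N\ge N_0$, and let $\la,\mu,\nu$ be signatures of length $N$ with coordinates in $[-CN,CN]$ and $c_{\la\mu}^\nu\ne0$. Then
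$$
\Bigl|\frac1{N^2}\log c_{\la\mu}^\nu-S(\bar\la,\bar\mu,\bar\nu)\Bigr|\le\eps .
$$
\end{theorem}

The proof rests on the two bounds below. For a hive $h$ on $N\Delta$ and a continuous hive $H$, write $d(h,H)=\max_p|N^{-2}h(p)-H(p/N)|$.

\begin{proposition}\label{bounds}
Let $H$ be a continuous hive that is Lipschitz, and let $C,\eps>0$. There is $\gamma>0$ such that the following holds for large $N$.

(1) At most $\exp(N^2(\cS(H)+\eps))$ integer hives on $N\Delta$ satisfy $h(0)=0$, $|\nabla h|\le CN$ and $d(h,H)\le\gamma$.

(2) If a hive $h$ on $N\Delta$ has integer boundary values and $d(h,H)\le\gamma$, then at least $\exp(N^2(\cS(H)-\eps))$ integer hives have the same boundary values.
\end{proposition}
\begin{proof}
Fix $\eps'>0$ and a positive function $\delta(s)$, both to be chosen below. Almost every $z\in\Delta$ is a Lebesgue point of $\sigma(DH)$ at which $H$ has a second order expansion. Let $s=DH(z)$. Within distance $2r$ of $z$, the function $H$ differs from $Q_s$ plus an affine function by $o(r^2)$. Hives are concave along lattice lines, so closeness of values implies closeness of increments. Hence for every small $r$ there is $\gamma>0$ such that, for large $N$, the bound $d(h,H)\le\gamma$ implies
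\begin{equation}\label{cell}
|\nabla(h-Q_s-N\ell)|\le\tfrac12\delta(s)rN\quad\text{on } N(z+r\Delta).
\end{equation}
Here $\ell$ is a linear function that depends only on $H$ and $z$.

By Vitali's covering theorem there are finitely many disjoint triangles $\Delta_j=z_j+r_j\Delta$ of this kind in the interior of $\Delta$ that cover all but $\eps'$ of its area and satisfy
$$
\Bigl|\sum_j\frac{r_j^2}2\,\sigma(s^j)-\cS(H)\Bigr|\le\eps',\qquad s^j=DH(z_j).
$$
The lattice points of $N\Delta_j$ form a triangle of size $r_jN+O(1)$. Let $\gamma$ be the smallest of the finitely many numbers obtained above.

(1) Choose $\delta(s)$ so that $Z_m(s,\delta(s))\le\exp((\sigma(s)+\eps')m^2/2)$ for large $m$. By (\ref{cell}), there are at most $\exp(N^2(\cS(H)+2\eps'))$ choices for the increments of $h$ on the triangles $N\Delta_j$. If $\eps'$ is small, Lemma \ref{easy}(1) shows that each choice has at most $e^{\eps N^2/2}$ completions.

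(2) For $s\in(0,\infty)^3$ take $\delta(s)$ from Corollary \ref{insert}, applied with $\eps'$. The triangles with other $s^j$ have $\sigma(s^j)=0$, and we ignore them. In the remaining triangles we modify $h$ independently by Corollary \ref{insert}, and then we apply Theorem \ref{known}(2). The rounding preserves the boundary increments and the increments on the inner triangles. So different choices give different integer hives with the boundary values of $h$. Since $\sigma_-=\sigma$, their number is at least $\exp(N^2(\cS(H)-3\eps'))$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider a sequence of triples of signatures of lengths $N\to\infty$, with uniformly bounded profiles and nonempty sets $\cK_N=\cK(\bar\la,\bar\mu,\bar\nu)$. These are closed subsets of one compact set of Lipschitz functions. Suppose that $\cK_N\to\cK$ in the Hausdorff metric. We claim that
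\begin{equation}\label{haus}
\frac1{N^2}\log c_{\la\mu}^\nu\to\sup_{H\in\cK}\cS(H).
\end{equation}
The interpolations of the hives counted by $c_{\la\mu}^\nu$ lie in $\cK_N$. Covering $\cK$ by finitely many of the neighborhoods from Proposition \ref{bounds}(1) gives the upper bound. Each $H\in\cK$ is a limit of some $H_N\in\cK_N$. The restriction of $N^2H_N(\cdot/N)$ to the lattice has exactly the boundary values of Theorem \ref{known}(1). So Proposition \ref{bounds}(2) gives the lower bound.

Define the {\it $k$-fold dilation} of a signature by multiplying each coordinate by $k$ and repeating it $k$ times. It has length $kN$ and the same profile. Let $c[k]$ be the coefficient of the dilated triple. For a fixed triple, (\ref{haus}) gives
\begin{equation}\label{dilate}
\lim_{k\to\infty}\frac1{(kN)^2}\log c[k]=S(\bar\la,\bar\mu,\bar\nu).
\end{equation}

Suppose that the theorem fails along a sequence of triples. Their sets $\cK_N$ are nonempty because $c_{\la\mu}^\nu\ne0$, and we may assume that $\cK_N\to\cK$. By (\ref{dilate}), choose $k_N$ such that $(k_NN)^{-2}\log c[k_N]$ is within $1/N$ of $S(\bar\la,\bar\mu,\bar\nu)$. The dilated triples have the same sets $\cK_N$, so (\ref{haus}) applies to both sequences with the same limit. Hence $N^{-2}\log c_{\la\mu}^\nu-S(\bar\la,\bar\mu,\bar\nu)\to0$, a contradiction.
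\end{proof}

\textbf{Remark.} For Young diagrams, dilation replaces each box by a $k\times k$ square. Thus (\ref{dilate}) gives the growth rate of the coefficient when three arbitrary diagrams with $c_{\la\mu}^\nu\ne0$ are magnified by a common factor.

\subsection{Large deviations for tensor products}

For a profile $\bl$ put
$$
\mathcal D(\bl)=\iint_{0<x<y<1}\log\Bigl(1+\frac{\bl(x)-\bl(y)}{y-x}\Bigr)dx\,dy .
$$
If the profiles $\bar\la$ are uniformly bounded and converge to $\bl$ in $L^1$, then $N^{-2}\log\dim V_\la\to\mathcal D(\bl)$. This follows from Weyl's dimension formula and dominated convergence.

\begin{theorem}\label{ldp}
Let $\la,\mu$ be signatures of length $N$ whose profiles are bounded by $C$ in absolute value and converge in $L^1$ to $\bl,\bm$ as $N\to\infty$. Let $\nu$ be distributed according to $P_{\la,\mu}$. Then $\bar\nu$ satisfies the large deviation principle in the space of profiles with the $L^1$ metric, with speed $N^2$ and good rate function
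$$
I(\bn)=\mathcal D(\bl)+\mathcal D(\bm)-\mathcal D(\bn)-S(\bl,\bm,\bn).
$$
\end{theorem}
\begin{proof}
The profile $\bar\nu$ takes $e^{O(N)}$ values, all in the compact set of profiles bounded by $2C$. So it suffices to prove two statements about sequences of signatures with uniformly bounded profiles $\bar\nu\to\bn$:

(a) every such sequence has $\limsup N^{-2}\log c_{\la\mu}^\nu\le S(\bl,\bm,\bn)$;

(b) some such sequence has $\liminf N^{-2}\log c_{\la\mu}^\nu\ge S(\bl,\bm,\bn)$.

\noindent By a diagonal argument they also show that $I$ is lower semicontinuous and infinite off that compact set.

Statement (a) follows from (\ref{haus}), since every limit set $\cK$ is contained in $\cK(\bl,\bm,\bn)$.

For (b), let $H\in\cK(\bl,\bm,\bn)$. We first approximate $H$ by integer hives. Put $n=\lfloor N^{1/3}\rfloor$ and $k=\lceil N/n\rceil$. The function
$$
g=\bigl\lfloor kn^2H(\cdot/n)+Q_{(2,2,2)}\bigr\rfloor
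$$
is an integer hive on $n\Delta$. Extend it piecewise linearly, and let $h(p)=k\,g(p/k)$ on $N\Delta$. Then $h$ is an integer hive with $|\nabla h|=O(N)$ and $d(h,H)\to0$. By concavity, the profiles of its boundary signatures $\la',\mu',\nu'$ converge in $L^1$ to $\bl,\bm,\bn$. By Proposition \ref{bounds}(2),
$$
\log c_{\la'\mu'}^{\nu'}\ge N^2\cS(H)-o(N^2).
$$

It remains to replace $\la',\mu'$ by $\la,\mu$. We have $\sum_i|\la_i-\la'_i|=o(N^2)$. By Pieri's rule, $V_{\la'}\subset V_\la\otimes V_\pi\otimes V_{\pi'}^*$ for some partitions $\pi,\pi'$ with $o(N^2)$ boxes. Since $V_\pi\otimes V_\pi$ embeds in $\operatorname{Sym}^{|\pi|}(\mathbb C^N\otimes\mathbb C^N)$, we have $\dim V_\pi=e^{o(N^2)}$. The same applies to $\pi'$ and to the partitions arising from $\mu$. Thus $V_{\la'}\otimes V_{\mu'}\subset V_\la\otimes V_\mu\otimes\mathcal W$, where $\dim\mathcal W=e^{o(N^2)}$ and all weights of $\mathcal W$ have $\ell^1$ norm $o(N^2)$.

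The representation $V_{\nu'}\otimes\mathcal W^*$ has at most $\dim\mathcal W$ irreducible components $V_\nu$, counted with multiplicity. For each of them $\nu'-\nu$ is a weight of $\mathcal W$. The sum of $c_{\la\mu}^\nu$ over these components is at least $c_{\la'\mu'}^{\nu'}$. So one of them satisfies $\log c_{\la\mu}^\nu\ge N^2\cS(H)-o(N^2)$, and its profile tends to $\bn$. A diagonal choice of $H$ proves (b).
\end{proof}

\end{document}
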